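# Finite-time blow-up and the sharp equivariant charge threshold for the Chern–Simons–Dirac equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern–Simons–Dirac equations on $\mathbb R^{1+2}$ are not globally regular. For every mass and every coupling constant $\kappa>0$, some smooth compactly supported spinors blow up in finite time. We also find the exact charge threshold in every equivariance class. Solutions of index $N\le0$ are global for arbitrarily large data. Solutions of index $N\ge1$ are global if their charge is below $2\pi\kappa N$, and blow-up occurs at charges arbitrarily close to this value.

## 1. Introduction

In the conventions of Huh and Oh [1], the Chern–Simons–Dirac system is

$$
D_t\psi+\alpha^jD_j\psi=-im\beta\psi,\qquad F_{\mu\nu}=-\frac2\kappa\,\epsilon_{\mu\nu\lambda}\,\psi^\dagger\alpha^\lambda\psi. \tag{CSD}
$$

Here $\psi:\mathbb R^{1+2}\to\mathbb C^2$, $D=\partial-iA$, $F=dA$ and $\epsilon_{012}=1$. The matrices $\alpha^1,\alpha^2,\beta$ are the Pauli matrices $\sigma^1,\sigma^2,\sigma^3$, and $\alpha^0=I$. We allow any $\kappa>0$ and $m\in\mathbb R$.

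The charge $\|\psi(t)\|_{L^2}^2$ is conserved and scaling critical, while the energy has no sign. The low-regularity theory has therefore aimed at $L^2$. The underlying question is whether the charge controls the solution for all time.

### Previous results

- Huh and Oh [1], and independently Okamoto [2], proved local well-posedness in $H^s$ for $s>1/4$. See [3, 4] for other gauges and [5] for the endpoint $B^{1/4}_{2,1}$. The preprint [6] states local well-posedness for $s>0$ in the Coulomb gauge.
- Chae and Oh [7] proved global existence for $m\neq0$ and compactly supported data that are small in $H^5$. They note that large-data global regularity, which is known for the abelian Chern–Simons–Higgs equations, is not available for (CSD). Lee and Yang [8] still list global existence as unknown in 2026.
- The system has static vortices governed by the Liouville equation [9, 10]. For the nonrelativistic self-dual Chern–Simons–Schrödinger equation, whose energy is nonnegative, Liu and Smith [11] proved an equivariant threshold theorem.

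To our knowledge, neither a singular solution nor a large-data global existence theorem was known for (CSD).

### New results

For $N\in\mathbb Z$, call $\psi$ **$N$-equivariant** if, in polar coordinates,

$$
\psi=r^{-1/2}\begin{pmatrix}e^{-iN\theta}f(r)\\ e^{i(1-N)\theta}g(r)\end{pmatrix}.
$$

Each $\psi_0\in C_c^\infty(\mathbb R^2;\mathbb C^2)$ generates a maximal smooth solution, unique up to gauge (Section 2). The following statements are gauge invariant and hold for all $\kappa>0$ and $m\in\mathbb R$.

**Theorem 1 (blow-up).** For every $N\ge1$ and $\epsilon>0$ there is an $N$-equivariant $\psi_0\in C_c^\infty$ with $\|\psi_0\|_{L^2}^2<2\pi\kappa N+\epsilon$ whose solution has finite forward lifespan.

**Theorem 2 (every equivariant singularity contains a vortex).** Let $\psi_0\in C_c^\infty$ be $N$-equivariant with forward lifespan $T<\infty$. Then $N\ge1$, and there are $t_n\to T$ and $\lambda_n=o(T-t_n)$ such that

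$$
\int_{|x|<\lambda_n r}|\psi(t_n,x)|^2\,dx\longrightarrow 2\pi\kappa N\,\frac{r^{2N}}{1+r^{2N}}\qquad\text{for every }r>0.
$$

The reflection $(f,g)(t)\mapsto(-f,g)(-t)$ only changes the sign of $m$. Hence the two theorems give:

**Corollary 3 (sharp threshold).** An $N$-equivariant $\psi_0\in C_c^\infty$ generates a global smooth solution if $N\le0$, or if $N\ge1$ and $\|\psi_0\|_{L^2}^2<2\pi\kappa N$. For every $N\ge1$ the constant $2\pi\kappa N$ is optimal.

By Theorem 2, the solutions of Theorem 1 concentrate charge at a point. In every gauge, they have no continuation in $C_tL^2_x$, and their $H^s$ norms are unbounded for all $s>0$. So no improvement of the local theory, even to $L^2$, can give global well-posedness.

We do not decide the case of charge exactly $2\pi\kappa N$, or global regularity at small charge without symmetry.

### Method

Theorem 2 is an analogue of Struwe's bubbling theorem for wave maps [12]. We do not have the monotonicity formula used there. Instead we show that rescaled limits do not radiate, and we prove a Liouville theorem for them. Rigidity of non-radiative solutions is an idea of Duyckaerts, Kenig and Merle [13], although our proof uses no channel-of-energy estimate. We select scales by a doubling argument as in [14].

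Theorem 1 uses modulation and an energy for a conjugated variable, following [15, 16]. The conjugation is nonlinear and covariant, as in the work of Kim, Kwon and Oh [17] on the Schrödinger model. As in [18], one unstable parameter is fixed by shooting. The exact identities (4.2) and (4.3) allow a single argument for all $N\geq1$ and all masses.

## 2. Local theory and reduction

Multiplying $\psi$ by $\sqrt{2/\kappa}$, we take $\kappa=2$. The threshold is then $4\pi N$.

Let $\mathring A$ be the decaying divergence-free solution of $\operatorname{curl}\mathring A=-|\psi_0|^2$, with $\mathring A_0=0$. In the Lorenz gauge, the Dirac equation and

$$
\partial_tA_0=\partial_1A_1+\partial_2A_2,\qquad \partial_tA_j=\partial_jA_0-\epsilon_{0j\lambda}\psi^\dagger\alpha^\lambda\psi
$$

form a semilinear symmetric hyperbolic system for $(A-\mathring A,\psi)$ with data $(0,\psi_0)$. Charge conservation propagates the constraint $F_{12}=-|\psi|^2$. Standard theory gives a unique maximal smooth solution, finite propagation speed and continuous dependence on the data.

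**Lemma 2.1.** If $T<\infty$ and $\sup_{0\le t<T}\|\psi(t)\|_{L^6}<\infty$, the solution extends beyond $T$.

*Proof.* Let $E_j$ be the sum of the $L^2$ norms of the spatial covariant derivatives of $\psi$ of order at most $j$. Commuting $j$ derivatives through the Dirac equation produces cubic terms with $j-1$ derivatives in total. For $j=1$ this gives $E_1'\lesssim\|\psi\|_6^3$.

The diamagnetic and Sobolev inequalities give $\|D^i\psi\|_6\lesssim E_{i+1}$. For $j\ge2$ at most one factor carries $j-1$ derivatives, so $E_j'\lesssim E_{j-1}^2E_j$. Thus every $E_j$ is bounded. The current is then bounded in every $H^j$. So are $A-\mathring A$, by its linear equation, and $\psi$. ∎

Equivariance is preserved, by uniqueness. Write $A=A_t\,dt+A_r\,dr+A_\theta\,d\theta$ and set

$$
h=-N-A_\theta,\qquad k=h+\tfrac12 .
$$

Using $D_1\pm iD_2=e^{\pm i\theta}(D_r\pm\frac irD_\theta)$, the system becomes

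$$
D_tf+\Big(D_r+\frac kr\Big)g=-imf,\qquad D_tg+\Big(D_r-\frac kr\Big)f=img, \tag{2.1}
$$

$$
h=-N+\int_0^r(|f|^2+|g|^2),\qquad h_t=-2\operatorname{Re}(\bar fg),\qquad [D_t,D_r]=\frac{2i}r\operatorname{Im}(\bar fg). \tag{2.2}
$$

The charge in $|x|<r$ equals $2\pi(h+N)$. Hence $h$ is nondecreasing in $r$, and $|k|\le k_*$ for a constant $k_*$ independent of time.

*Rescaling at $(t_0,\rho)$* means passing to $\rho^{1/2}(f,g)(t_0+\rho t,\rho r)$. It preserves the system, with $m$ replaced by $\rho m$.

For $N\ge1$ the vortex has $f=0$, $|g|=Q$ and $h=H$, where

$$
Q=\frac{2Nr^{N-1/2}}{1+r^{2N}},\qquad H=N\,\frac{r^{2N}-1}{r^{2N}+1}.
$$

These satisfy $H'=Q^2$, $rQ^2=N^2-H^2$ and $rQ'=-(H+\frac12)Q$.

## 3. Proof of Theorem 2

Translate time so that the solution lives on $[-T,0)$ and cannot be continued to $t=0$. Constants in this section may depend on the solution. Put

$$
p=\frac{f+g}{\sqrt2},\quad q=\frac{f-g}{\sqrt2},\quad L=D_t+D_r,\quad \underline L=D_t-D_r,\quad u=t-r,\quad v=t+r .
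$$

Then

$$
\begin{gathered}
Lp=\Big(\frac kr-im\Big)q,\qquad \underline Lq=-\Big(\frac kr+im\Big)p,\\
Lk=2|q|^2,\qquad \underline Lk=-2|p|^2,\qquad [L,\underline L]=-\frac{4i}r\operatorname{Im}(p\bar q).
\end{gathered} \tag{3.1}
$$

The support is bounded, so $|k/r\pm im|\le C/r$ on it. Since $k$ is bounded, $p$ is uniformly bounded in $L^2$ along the incoming lines $v=\text{const}$. In particular, $P(u):=|p|\big|_{v=0}$ belongs to $L^2(-2T,0)$.

We measure concentration by the scale-invariant function $\Theta=r|q|^2$.

**Lemma 3.1.** We have

$$
|q|\le Cr^{-1/2},\qquad |\underline LLq|\le Cr^{-2}(|p|+|q|),\qquad |Lq|\le Cr^{-3/2}, \tag{3.2}
$$

$$
|p|\le P(u)+Cr^{-1/2}\quad\text{for }v\le0. \tag{3.3}
$$

Moreover, for each $\delta>0$, $\Theta\to0$ as $(t,r)\to(0,0)$ within the region $r\ge\delta|t|$.

*Proof.* Integrate the equation for $\underline Lq$ from the initial time and apply Cauchy–Schwarz. This gives the bound on $q$. The second bound follows from it, (3.1), and $\underline LLq=L\underline Lq-[L,\underline L]q$. Integrating the second bound in the same way gives the third. Integrating $Lp$ up to $v=0$ gives (3.3).

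Now fix $(u_1,v_1)$ near the origin with $r\ge\delta|t|$. For $-T\le u\le u_1$ and $v$ between $0$ and $v_1$, we have $r\gtrsim_\delta|u|$ and $|v|\le|u_1|$. Let $Z(u)$ be the maximum of $|q|$ over these $v$. Integrating the equation for $p$ from $v=0$, and then the equation for $q$ from $u=-T$, gives

$$
Z(u)\le C+C_\delta\int_{-T}^u\Big(\frac{P(s)}{|s|}+\frac{|u_1|}{s^2}Z(s)\Big)ds .
$$

By Gronwall's inequality, $Z(u_1)\lesssim_\delta1+\int_{-T}^{u_1}P(s)|s|^{-1}ds$. This is $o(|u_1|^{-1/2})$ because $P\in L^2$. Since $r\le|u_1|$, the claim follows. ∎

**Lemma 3.2 (ε-regularity).** There are $\eta_0,C>0$ with the following property. If $-T\le t_0-R<t_0<0$ and $\Theta\le\eta_0$ on $[t_0-R,t_0]\times(0,R]$, then

$$
(|p|+|q|)(t_0,r)\le CR^{-3/4}r^{1/4}\qquad\text{for }r\le R/4 .
$$

*Proof.* Let $d=\min(t-t_0+R,\,R-r)$, and let $M$ be the maximum of $d^{3/4}r^{-1/4}|q|$ on the rectangle. It is attained because $q=O(r^{1/2})$. It suffices to bound $M$, since $p$ is then estimated by integrating $Lp$ from the axis.

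Suppose there are rectangles on which $\sup\Theta\to0$ and $M=M_n\to\infty$. At a maximum point $(t_n,r_n)$ put $\epsilon_n=\Theta^{1/2}$ and $\Lambda_n=d/r_n$. Since $M_n=\epsilon_n\Lambda_n^{3/4}$, we have $\Lambda_n\to\infty$ and $r_n\to0$.

*Passing to a limit.* Rescale at $(t_n,r_n)$ and divide $p,q$ by $\epsilon_n$. The resulting functions satisfy $|q_n(0,1)|=1$ and, for $t\le0$,

- $|q_n|\le2r^{1/4}$ when $|t|,r\le\Lambda_n/2$, by maximality;
- $|p_n|\le Cr^{1/4}$ when $|t|,r\le\Lambda_n/4$, by integration from the axis;
- $|\underline Lq_n|+|Lq_n|\le Cr^{-3/4}$ when $|t|,r\le\Lambda_n/8$.

To bound $Lq_n$, integrate the middle inequality of (3.2) from $r=\Lambda_n/8$. There $|Lq_n|\le C\Lambda_n^{-3/2}/\epsilon_n\le C\Lambda_n^{-3/4}$.

Put $k_0=\frac12-N$. In the gauge $A_r=0$, $A_t(t,0)=0$, equations (2.2) give $|k-k_0|\lesssim\epsilon_n^2r^{3/2}$ and $|A_t|\lesssim\epsilon_n^2r^{1/2}$. So a subsequence of $q_n$ converges locally uniformly. So does $p_n$, by integration from the axis.

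The limit solves the linear system (2.1) on $t\le0$, with $k=k_0$, $m=0$ and $A_t=A_r=0$. It satisfies

$$
|p|+|q|\le Cr^{1/4},\qquad |\partial_tq|\le Cr^{-3/4},\qquad |q(0,1)|=1 .
$$

*The limit vanishes.* The corresponding spinor $\psi$ is $O(|x|^{-1/4})$, so it solves the free Dirac equation across the axis. For $\chi\in C_c^\infty(0,\infty)$ put $\Psi=\partial_t\int\chi(s)\psi(t-s)\,ds$. This is a smooth free solution, and its $q$-component satisfies $|\tilde q|\lesssim(1+r)^{-3/4}$. Charge conservation in the forward cone from $(-\tau,0)$ gives

$$
\int_{|x|<\tau}|\Psi(0)|^2dx=4\pi\int_0^\tau|\tilde q(r-\tau,r)|^2dr. \tag{3.4}
$$

The right side is bounded in $\tau$, so $\Psi(0)\in L^2$. The same holds for all time derivatives, so $\Psi(0)\in H^\infty$. By the Riemann–Lebesgue lemma, $\Psi\to0$ pointwise as $t\to-\infty$. Dominated convergence in (3.4) now gives $\Psi(0)=0$.

As $\chi$ was arbitrary, $\psi$ is static. Thus $f=c_1r^{k_0}$ and $g=c_2r^{-k_0}$. Since $|k_0|\ge\frac12$, the bound $Cr^{1/4}$ forces $c_1=c_2=0$, a contradiction. ∎

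**Lemma 3.3 (compactness).** Let $t_n\to0$ and $r_n=o(|t_n|)$, and rescale at $(t_n,r_n)$. After gauge transformations and passage to a subsequence, $q_n\to q$ and $k_n\to k$ locally uniformly on $\mathbb R\times(0,\infty)$, and $p_n\to p$ in $L^2_{\rm loc}$. The limit is a smooth solution of (3.1) with $m=0$. Its covariant derivatives of order $j$ satisfy

$$
|D^jp|+|D^jq|\le C_jr^{-1/2-j}\qquad(j\ge0). \tag{3.5}
$$

*Proof.* Choose the gauge in which $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r-ia_n$, with $a_n=0$ on $r=1$. Then $La_n=\frac4r\operatorname{Im}(p_n\bar q_n)$.

The rescaled function $P_n(u)=r_n^{1/2}P(t_n+r_nu)$ tends to $0$ in $L^2_{\rm loc}$. On compact sets, $|p_n|+|a_n|\lesssim1+P_n(u)$. By (3.1) and (3.2), $q_n$ and $k_n$ are therefore equicontinuous, and we may assume that they converge. Define

$$
p(t,r)=-\int_0^\infty\Big(\frac krq\Big)(t+s,r+s)\,ds .
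$$

Integrate $Lp_n$ out to a large fixed radius and use (3.3). This shows that $|p_n-p|\le P_n(u)+o(1)$ locally uniformly. Likewise $|a_n-a|\lesssim P_n(u)+o(1)$, where $a$ solves the limiting transport equation. So the equations pass to the limit along characteristics, and (3.5) holds for $j=0$.

For higher derivatives, suppose that $LU=\Phi$, where $U$, $\Phi$, $\underline L\Phi$ are continuous and are $O(r^{-\gamma})$, $O(r^{-\gamma-1})$, $O(r^{-\gamma-2})$ for some $\gamma>0$. Differentiating $U=-\int_0^\infty\Phi(t+s,r+s)\,ds$ gives

$$
\underline LU(t,r)=-\int_0^\infty\big[\underline L\Phi+i\,(a-a(t,r))\Phi\big](t+s,r+s)\,ds .
$$

Since $La=O(r^{-2})$, this is continuous and $O(r^{-\gamma-1})$. The same statement holds with $L$ and $\underline L$ exchanged, after a $C^1$ change of gauge.

Apply this inductively to $U=\underline L^jp$ and $U=L^jq$. For $j=0$ the hypotheses follow from (3.1). For $j\ge1$, by (3.1), the source $\Phi$ contains derivatives of $p,q$ of order at most $j-1$, so the hypotheses follow by induction. The equations reduce mixed derivatives to lower order. This proves smoothness and (3.5). ∎

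**Lemma 3.4 (Liouville theorem).** There is $\eta_1=\eta_1(k_*)>0$ with the following property. If a nonzero limit in Lemma 3.3 satisfies $\Theta\le\eta_1$ for all $t\in\mathbb R$ and $r\ge2$, then

$$
f=0,\qquad h=\mu\tanh\big(\mu\log(r/\lambda_*)\big)\qquad\text{for some }\mu,\lambda_*>0. \tag{3.6}
$$

*Proof.* Put

$$
M_j=\sup_{t\in\mathbb R,\ r\ge2}r^{j+1/2}\max(|D_t^jp|,|D_t^jq|).
$$

These are finite by (3.5), and the formula for $p$ gives $M_0\le(1+2k_*)\eta_1^{1/2}$. On a line $r=\text{const}$, the operator $D_t$ is conjugate to $\partial_t$ by a phase. The Landau–Kolmogorov inequality therefore gives

$$
M_i\le C_jM_0^{1-i/j}M_j^{i/j}\qquad(0\le i\le j). \tag{3.7}
$$

The terms containing $k$ cancel in $\partial_r(\bar fg)$, so

$$
\bar fg=\int_r^\infty\big(g\,\overline{D_tg}+\bar f\,D_tf\big)\,ds. \tag{3.8}
$$

By (2.2), both $k_t$ and $r[D_t,D_r]$ are real-linear in $\bar fg$. Hence

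$$
\Big|LD_t^jp-\frac krD_t^jq\Big|\le\frac{C_j}r\sum_{i<j}|\partial_t^i(\bar fg)|\,|D_t^{j-1-i}(p,q)|, \tag{3.9}
$$

and the same bound holds for $\underline LD_t^jq+\frac krD_t^jp$.

After substituting (3.8), each term on the right is cubic with exactly $j$ time derivatives. By (3.7), it is at most $C_jM_0^2M_jr^{-j-3/2}$ for $r\ge2$. Integrating along characteristics from $r=\infty$ yields

$$
M_j\le\Big(\frac{k_*}{j+1/2}+C_jM_0^2\Big)M_j ,
$$

where $C_j$ depends only on $j$. Fix $j>2k_*$ and take $\eta_1$ small. Then $M_j=0$, and so $M_1=0$ by (3.7).

Let $y(r)=\sup_t|D_t(p,q)|$. On any interval $[r_0,2]$ with $r_0>0$, (3.8) and (3.9) with $j=1$ give $y(r)\le C(r_0)\int_r^2y$. Thus $y\equiv0$, and $\bar fg\equiv0$ by (3.8). So $k$ is independent of $t$. Each of $f,g$ solves a homogeneous linear ODE in $r$, so one of them vanishes identically.

If $g=0$, then $(rk_r)_r=(1+2k)k_r$, so $rk_r=(k+\frac12)^2-\text{const}$. This has no bounded increasing solution on $(0,\infty)$, since the right side is negative between its zeros. Hence $f=0$. Then $rh_r=\text{const}-h^2$, whose bounded increasing solutions are (3.6). ∎

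Fix $\eta=\min(\eta_0,\eta_1)$.

**Lemma 3.5 (selection of a scale).** Let $s_n\to0$ and $0<\rho_n\le R_n\le|s_n|/2$, with $\Theta(s_n,\rho_n)\ge\eta$. Suppose that for each $\delta>0$ and all large $n$,

$$
\Theta<\eta\quad\text{on}\quad\{|t-s_n|\le R_n,\ \delta R_n\le r\le R_n\}.
$$

Then there are $(t_n,r_n)$ with $|t_n-s_n|+r_n=o(R_n)$ at which a rescaled limit has the form (3.6).

*Proof.* The hypothesis holds with some sequence $\delta=\delta_n\to0$. Start at $(s_n,\rho_n)$. From $(t,r)$, move whenever possible to a point $(t',r')$ with

$$
\Theta(t',r')\ge\eta,\qquad 2r\le r'\le R_n,\qquad |t'-t|\le\delta_n^{-1/2}r .
$$

By induction, all radii are at most $\delta_nR_n$ and the total time displacement is at most $2\delta_n^{1/2}R_n$. The process therefore stops, at a point $(t_n,r_n)$. The limit there has $\Theta(0,1)\ge\eta$, and $\Theta\le\eta$ for all $t$ and all $r\ge2$. Apply Lemma 3.4. ∎

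**Proof of Theorem 2.** Suppose that $\Theta\le\eta$ near $(0,0)$. Then Lemma 3.2 gives $|\psi|\le Cr^{-1/4}$ near the axis. Away from the axis, $q$ is bounded by (3.2) and $p$ is bounded by integrating $Lp$. Thus $\|\psi\|_{L^6}$ is bounded, contradicting Lemma 2.1.

So there are $(s_n,\rho_n)\to(0,0)$ with $\Theta\ge\eta$. By Lemma 3.1, $\rho_n=o(|s_n|)$ and Lemma 3.5 applies with $R_n=|s_n|/2$. We obtain a limit (3.6) at points $(t_n,r_n)$ with $r_n=o(|t_n|)$. Since $h\ge-N$, we have $0<\mu\le N$. In particular $N\ge1$.

Suppose that $\mu<N$. Choose $\sigma>0$ so small that the limit has $h(\sigma)<0$ and $\Theta<\eta/2$ on $r\le\sigma$. Put $R_n'=\sigma r_n$.

If $\Theta\le\eta$ on $[t_n-R_n',t_n]\times(0,R_n']$ for infinitely many $n$, Lemma 3.2 gives $h(t_n,\delta R'_n)\le-N+C\delta^{3/2}$. For small $\delta$ this contradicts the bound $h>-\mu$ for the limit. So for large $n$ these rectangles contain points with $\Theta\ge\eta$.

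By locally uniform convergence, Lemma 3.5 applies to these points with radii $R_n'$. It produces a second limit of the form (3.6). By monotonicity in $r$, this limit has $h\le0$ everywhere, which is impossible.

Hence $\mu=N$, and the theorem follows with $\lambda_n=\lambda_*r_n$. ∎

## 4. Proof of Theorem 1

Fix $N\ge1$. Implicit constants in this section depend only on $N$. We replace $D_t$ by $D_t-im$, which does not change (2.2).

### 4.1. Exact identities

Define

$$
\mathcal A=D_r+\frac{k-1}r,\qquad \mathcal A^*=-D_r+\frac{k-1}r,
$$

$$
w=\frac1r\mathcal A(rg),\qquad z=\mathcal Af,\qquad Y=\mathcal A^*z,\qquad X=-\mathcal Aw-\frac2rf^2\bar g .
$$

These four functions are $r^{1/2}$ times profiles of smooth functions on the plane, so they vanish at the axis. By (2.2),

$$
[D_t,\mathcal A]=-\frac2rf\bar g,\qquad [D_t,\mathcal A^*]=-\frac2r\bar fg .
$$

It follows that

$$
\begin{aligned}
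D_tf&=-w-2imf,& D_tg&=-z+\frac{2h}rf,\\
D_tw&=Y+\frac2r|f|^2f,& D_tz&=X-2imz.
\end{aligned} \tag{4.1}
$$

The first line is (2.1). For the third identity, compute $rD_tw=\mathcal A(-rz+2hf)-2|g|^2f=rY+2|f|^2f$.

Differentiating once more gives, with $S=\frac6rf\bar gw$,

$$
\begin{aligned}
D_tX&=-\mathcal AY+S-\frac4r|f|^2z+\frac{8im}rf^2\bar g,\\
D_tY&=\mathcal A^*X-\frac2r\bar fgz-2imY .
\end{aligned} \tag{4.2}
$$

The first of these uses the cancellation between

$$
\begin{aligned}
\mathcal A\Big(\frac2r|f|^2f\Big)&=\frac4r|f|^2z+\frac2rf^2\bar z-\frac{4h}{r^2}|f|^2f,\\
D_t\Big(\frac2rf^2\bar g\Big)&=-\frac4rf\bar gw-\frac{8im}rf^2\bar g-\frac2rf^2\bar z+\frac{4h}{r^2}|f|^2f .
\end{aligned}
$$

Since $r\bar gY=-\partial_r(r\bar gz)+r\bar wz$, we also have

$$
\partial_t(r\bar gw)+\partial_r(r\bar gz)=r(\bar wz-\bar zw)+2h\bar fw+2|f|^2f\bar g. \tag{4.3}
$$

Finally, differentiation in $r$ verifies

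$$
\Pi:=r|g|^2+h^2-N^2=\int_0^r\big(2s\operatorname{Re}(\bar gw)+2h|f|^2\big)ds. \tag{4.4}
$$

### 4.2. Estimates at a fixed time

Define the scale $\lambda$ by $h(\lambda)=0$, and assume $g(\lambda)\ne0$. Introduce the gauge-invariant parameters

$$
\phi=\frac f{rg}\Big|_{r=\lambda},\qquad c=\frac w{rg}\Big|_{r=\lambda}-2\phi^2,\qquad b=\lambda|\phi| .
$$

For a radius $\ell$, define the local energy

$$
\mathcal E=\int_0^\ell(|X|^2+|Y|^2)\,dr+\frac{|z(\ell)|^2}{20\,\ell}.
$$

By scaling and a gauge transformation, we may *normalize* at any one time so that $\lambda=1$, $A_r=0$ and $g(1)>0$. We then put

$$
G(r)=g(1)\exp\Big(-\int_1^r\frac ks\,ds\Big),\qquad \varepsilon=\mathcal E^{1/2},\qquad \langle r\rangle=1+r,\qquad\omega=\sqrt{\log(3+r)} .
$$

**Lemma 4.1.** Let $K\ge1$. Consider a normalized smooth equivariant spinor on $r\le\ell$ with

$$
g(1)\le2N,\qquad |c|\le b^2,\qquad \varepsilon\le Kb^3,\qquad 2\le\ell\le4/b .
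$$

If $b>0$ is small enough in terms of $K$, then on $(0,\ell]$,

$$
\begin{aligned}
&|h-H|\le b^{3/2},\qquad G=(1+O(b))Q,\qquad |z|\lesssim\varepsilon r^{1/2}\omega,\\
&f=\phi rG+O(Kb^3r\langle r\rangle^{1/2}\omega),\\
&w=\big(c+2(1-H)\phi^2\big)rG+O(Kb^3r^{1/2}),\\
&g=G+O(b^2r^{1/2}+Kb^3r^{3/2}).
\end{aligned}
$$

*Proof.* Since $\mathcal A(rG)=0$, the definitions integrate to

$$
\begin{aligned}
z&=-\frac1{rG}\int_0^rsGY, & f&=rG\Big(\phi+\int_1^r\frac z{sG}\Big),\\
w&=rG\Big(c+2\phi^2-\int_1^r\frac{X+2f^2\bar g/s}{sG}\Big), & g&=G\Big(1+\int_1^r\frac wG\Big).
\end{aligned} \tag{4.5}
$$

By the definition of $\Pi$,

$$
r(h-H)'=-(h+H)(h-H)+\Pi+r|f|^2,\qquad (h-H)(1)=0. \tag{4.6}
$$

*Preliminary bounds for $r\le1$.* Here $h\le0$, so $rG(r)/(sG(s))\le(r/s)^{1/2}$ for $r\le s\le1$. Also $\|g\|_{L^2(0,1)}^2\le N$. Formulas (4.5) give successively

$$
|z|\le\varepsilon r^{1/2},\qquad |f|\lesssim br^{1/2},\qquad |w|\lesssim b^2 .
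$$

Hence $|\Pi|+r|f|^2\lesssim b^2r$ by (4.4). In particular $g(1)=N+O(b^2)$. Integrating (4.6) inward, with $h+H\le H$, gives

$$
|h-H|\lesssim b^2\int_r^1(r/s)^Nds\lesssim b^2r^{1/2}.
$$

Thus $G=(1+O(b^2))Q$ on $(0,1]$.

*Continuity argument.* Let $r_0\le\ell$ be maximal with $|h-H|\le b^{3/2}$ on $(0,r_0]$. On this interval, $G=(1+O(b))Q$ and $\|g\|_{L^2}\lesssim1$. The kernel $rG(r)/(sG(s))$ is $O(1)$ for $1\le s\le r$, and $O((r/s)^{3/2})$ for $r\le s\le1$.

If $N=1$ or $r\le2$, the bound on $z$ follows from (4.5) by Cauchy–Schwarz. If $N\ge2$ and $2\le r\le r_0$, then $k-1\ge1$ on all of $[2,\ell]$, because $H(2)>\frac32$ and $h$ is monotone. Integrating $z'=\frac{k-1}rz-Y$ inward from $\ell$ then gives

$$
|z(r)|\le\frac r\ell|z(\ell)|+\int_r^\ell\frac rs|Y|\,ds\lesssim\varepsilon r^{1/2}.
$$

The estimate for $f$ now follows from (4.5).

That estimate implies $|f^2-\phi^2s^2G^2|/s\lesssim K^2b^4\log(1/b)\le b^3$. By Cauchy–Schwarz,

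$$
w=rG\Big(c+2\phi^2-2\phi^2\int_1^rG\bar g\Big)+O(Kb^3r^{1/2}).
$$

In particular $|w|\lesssim b^2rQ+Kb^3r^{1/2}$, which gives the estimate for $g$. Consequently $\int_1^rG\bar g=H+O(b)$, which gives the estimate for $w$.

These bounds yield $|\Pi|+r|f|^2\lesssim K^2b^2\log^2(1/b)$. Since $h+H\ge0$ for $r\ge1$, (4.6) gives $|h-H|\lesssim K^2b^2\log^3(1/b)$. This is less than $\frac12b^{3/2}$, so $r_0=\ell$. ∎

### 4.3. The bootstrap

Put

$$
I(R)=\int_0^Rr^2Q^2dr,\qquad B(R)=R^3Q(R)^2 .
$$

The equations for $Q$ and $H$ give

$$
(r^3Q^2)'=2(1-H)r^2Q^2,\qquad (Hr^3Q^2)'=r^3Q^4+2H(1-H)r^2Q^2. \tag{4.7}
$$

As $R\to\infty$, we have $(B+\sqrt{B\log R})/I\to0$. Indeed, $B\to4$ and $I\sim4\log R$ when $N=1$, while $B=O(R^{-2})$ when $N\ge2$.

We choose constants in this order: $\delta$ small, $K$ large, $R$ large, $b_*$ small. Writing $I=I(R)$ and $B=B(R)$, we require

$$
K\big(B+\sqrt{B\log R}\big)\le\delta^3I. \tag{4.8}
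$$

The notation $o(1)$ refers to $b_*\to0$ with $\delta,K,R$ fixed.

For a solution with $\phi\ne0$, define

$$
\tau=-\frac1{2\phi},\qquad \ell=2\operatorname{Re}\tau,\qquad \nu=\int_0^{R\lambda}r\bar gw\,dr .
$$

The number $\operatorname{Re}\tau$ predicts the time remaining until collapse. We use $\mathcal E$ with this choice of $\ell$. The bootstrap conditions are

$$
\begin{gathered}
N/2\le\lambda^{1/2}|g(\lambda)|\le2N,\qquad |c|\le|\phi|^2,\qquad |\nu|\le\delta^2Ib^2,\\
\mathcal E\le K^2b^6\lambda^{-4},\qquad |m|\lambda\le b^3,\qquad b\le b_*,
\end{gathered} \tag{B}
$$

and

$$
|\operatorname{Im}\tau|\le\delta\operatorname{Re}\tau. \tag{E}
$$

**Proposition 4.2.** Suppose that at $t=0$ all inequalities in (B) are strict and $z=X=0$ on $r\le\ell$. Suppose that $h(\infty)-N$ is small enough in terms of $b_*$. If (B) and (E) hold on $[0,t_1]$, then all inequalities in (B) are strict there, and

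$$
|\tau'+1|\le2\delta^2. \tag{4.9}
$$

*Proof.* We compute at a fixed time, normalized as above. Then $|m|\le b^3$ and Lemma 4.1 applies. It improves the first condition in (B) at once. By (E),

$$
\operatorname{Re}\phi=-b(1+O(\delta^2)),\qquad |\operatorname{Im}\phi|\le\delta b,\qquad \ell=(1+O(\delta^2))/b .
$$

**Step 1: the parameters.** Lemma 4.1 and (4.7) give

$$
\nu=cI+\phi^2B+o(b^2). \tag{4.10}
$$

Thus $|c|\le2\delta^2b^2$, which improves the second condition.

By (2.2), $\lambda'=-h_t/h_r=2\operatorname{Re}\phi/(1+b^2)$. Also

$$
\partial_r\frac f{rg}=\frac z{rg}-\frac{fw}{rg^2},\qquad
\partial_t\frac f{rg}=-\frac{w+2imf}{rg}+\frac{fz}{rg^2}-2h\Big(\frac f{rg}\Big)^2 .
$$

Evaluating at $r=1$, where $h=0$, we get $\phi'=-2\phi^2-c+O(Kb^4)$. This proves (4.9), together with

$$
(\log\lambda)'=-2b+O(\delta^2b),\qquad(\log b)'=O(\delta^2b). \tag{4.11}
$$

So $\lambda b^{-3}$ decreases, and the condition on $m$ stays strict.

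**Step 2: the bound on $\nu$.** Integrate (4.3) over $(0,R\lambda)$. The boundary terms are

$$
R\lambda'(r\bar gw)(R)=O(Bb^3)+o(b^3),\qquad (r\bar gz)(R)=O\big(Kb^3\sqrt{B\log R}\big).
$$

By Lemma 4.1 and (4.7), the integral of the right side is

$$
2\bar\phi c\,(I-B/2)+2|\phi|^2\phi\,H(R)B+o(b^3).
$$

Using (4.8) and (4.10), we obtain $\nu'=2\bar\phi\nu+O(\delta^3Ib^3)$. Whenever $|\nu|=\delta^2Ib^2$, it follows that

$$
\big(\log(|\nu|/b^2)\big)'=-2b+O(\delta b)<0 .
$$

Equality therefore never occurs for a first time.

**Step 3: the energy.** Put $\sigma=1/10$. For small $b$, we have $Kb\langle r\rangle\omega\le\langle r\rangle^\sigma$ on $(0,\ell]$. Lemma 4.1 and (4.1) then give, with constants independent of $K$,

$$
\begin{gathered}
|g|\lesssim\langle r\rangle^{-3/2+\sigma},\qquad \frac{|f|}r+|D_tg|\lesssim b\langle r\rangle^{-3/2+\sigma},\\
|w|+|D_tf|\lesssim b^2\langle r\rangle^{-1/2+\sigma},\qquad |z|\lesssim\varepsilon r^{1/2}\langle r\rangle^\sigma .
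\end{gathered}
$$

In the same way,

$$
\begin{gathered}
|S|\lesssim b^3\langle r\rangle^{-7/2+3\sigma},\qquad
D_tS=\frac6rf\bar gY+O\big(b^4r^{-1}\langle r\rangle^{-5/2+3\sigma}\big),\\
\frac{f\bar g}r=\phi G^2+O\big(b^2\langle r\rangle^{-2+2\sigma}\big).
\end{gathered} \tag{4.12}
$$

Differentiate $\mathcal E$ using (4.2). Since $D_rz=-Y+\frac{k-1}rz$, the terms at $r=\ell$ are

$$
\ell'(|X|^2+|Y|^2)-2\operatorname{Re}(\bar XY)+\frac{\operatorname{Re}\big(\bar z(X-\ell'Y)\big)}{10\,\ell}+\frac{\ell'(h-1)}{10\,\ell^2}|z|^2 .
$$

By (4.9), $-3\le\ell'\le-\frac32$. The first two terms sum to at most $-\frac12(|X|^2+|Y|^2)$. The third is at most $\frac12(|X|^2+|Y|^2)+|z|^2/(20\ell^2)$. The fourth is at most $o(1)|z|^2/\ell^2$, because $h(\ell)\ge1-o(1)$. The total is thus at most $(1+o(1))\mathcal E/\ell$.

The last two terms in the equation for $X$ have $L^2$ norms $O(b^2\varepsilon)$ and $O(b^5)$. Therefore

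$$
\mathcal E'\le\tfrac32b\varepsilon^2+2\operatorname{Re}\int_0^\ell\bar XS-4\operatorname{Re}\int_0^\ell\frac{f\bar g}r\bar zY+O(b^5\varepsilon).
$$

To remove the term containing $S$, put $\mathcal C=2\operatorname{Re}\int_0^\ell\bar zS$. By (4.12), $|\mathcal C|\lesssim b^3\varepsilon$ and

$$
\mathcal C'=2\operatorname{Re}\int_0^\ell\bar XS+12\operatorname{Re}\int_0^\ell\frac{f\bar g}r\bar zY+O(b^4\varepsilon).
$$

Subtract, and use (4.12) and $|\operatorname{Im}\phi|\le\delta b$:

$$
(\mathcal E-\mathcal C)'\le2b\varepsilon^2+O(b^4\varepsilon)-16\operatorname{Re}\phi\int_0^\ell G^2\operatorname{Re}(\bar zY).
$$

The last term is nonpositive. Indeed $\operatorname{Re}\phi<0$, and integration by parts gives

$$
\int_0^\ell G^2\operatorname{Re}(\bar z\mathcal A^*z)=-\tfrac12G(\ell)^2|z(\ell)|^2-\int_0^\ell\frac{G^2}r|z|^2\le0 .
$$

Take $K$ large and undo the normalization. Then $(\mathcal E-\mathcal C)'\le3K^2b^7\lambda^{-5}$, whereas (4.11) gives $(b^6\lambda^{-4})'\ge7b^7\lambda^{-5}$. Since $\mathcal E(0)=\mathcal C(0)=0$,

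$$
\mathcal E\le\big(\tfrac37K^2+O(K)\big)b^6\lambda^{-4}\le\tfrac12K^2b^6\lambda^{-4}.
$$

The choices of $\delta$ and $K$ here do not depend on $R$.

**Step 4: the charge bounds $b$.** Normalize again, and evaluate (4.4) at $r_1=b^{-1}(\log\frac1b)^{-1/3}\le\ell$. Write $I_1=I(r_1)$ and $B_1=B(r_1)$, so that $B_1=o(I_1)$.

On $(0,r_1)$, the error term for $f$ in Lemma 4.1 has squared $L^2$ norm $O(K^2b^6r_1^4\log\frac1b)=o(b^2)$. The error terms for $g$ and $w$ contribute $O(K^2b^3r_1)=o(b^2)$ to $\int s\bar gw$. Moreover,

$$
r_1|g(r_1)|^2\lesssim r_1^{-2N}+o(b^2)=o(b^2I_1).
$$

For $N=1$ the last step uses $I_1\sim4\log\frac1b$. Hence (4.7) gives

$$
h(r_1)^2-N^2=2\operatorname{Re}(cI_1+\phi^2B_1)+2b^2(I_1-B_1/2)+o(b^2I_1)\ge b^2I_1 .
$$

Since $0\le h(r_1)\le h(\infty)$, we obtain $b^2\lesssim h(\infty)^2-N^2$. The right side is conserved and small by hypothesis, so $b\le b_*/2$. ∎

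### 4.4. Initial data

For small $\zeta\in\mathbb C$ we solve the ordinary differential equations $z=X=0$, with $A_r=0$. Put $s=r^2$ and

$$
g=r^{N-1/2}\hat g(s),\quad f=r^{N+1/2}\hat f(s),\quad w=r^{N+1/2}\hat w(s),\quad h=-N+s\hat h(s).
$$

The equations become

$$
2\hat f'+\hat h\hat f=0,\qquad 2\hat g'+\hat h\hat g=\hat w,\qquad 2\hat w'+\hat h\hat w=-2s^{N-1}\hat f^2\bar{\hat g},
$$

$$
\hat h(s)=\frac1{2s}\int_0^sy^{N-1}\big(|\hat g|^2+y|\hat f|^2\big)dy .
$$

Prescribe

$$
\hat g(0)=2N,\qquad \hat f(0)=2N\zeta,\qquad \hat w(0)=4N(N+1)\zeta^2 .
$$

Averaging over $(0,s)$ preserves $C^j$ regularity. Picard iteration therefore gives a local solution, smooth in $s\ge0$ and in $\zeta$. The associated spinor

$$
\big((x_1-ix_2)^N\hat f(|x|^2),\ (x_1-ix_2)^{N-1}\hat g(|x|^2)\big)
$$

is smooth at the origin.

For $\zeta=0$ this is the vortex. Under $\zeta\mapsto-\zeta$, the function $f$ is odd and $g,w$ are even. On each fixed interval, smooth dependence gives

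$$
g=Q+O(|\zeta|^2),\qquad f=\zeta rQ+O(|\zeta|^3),\qquad w=2(1-H)\zeta^2rQ+O(|\zeta|^4).
$$

Consequently

$$
\lambda=1+O(|\zeta|^2),\quad \phi=\zeta+O(|\zeta|^3),\quad c=O(|\zeta|^4),\quad \nu=\zeta^2B+O_R(|\zeta|^4).
$$

Lemma 4.1, with $\mathcal E=0$, bounds the solution for as long as it exists in $r\le4\lambda/b$. So it exists on $r\le3/|\zeta|$, and there $h\le N+O(|\zeta|^{3/2})$.

Take $\zeta=-b_0e^{-i\vartheta}$ with $|\vartheta|\le2\delta$. Multiply the spinor by $\chi(b_0r)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[0,2]$, and $\chi$ is supported in $[0,3)$. Finally, rescale by a fixed factor so that $|m|\lambda<b^3$.

This gives a continuous family of $N$-equivariant data $\psi_0^\vartheta\in C_c^\infty$ with

$$
\|\psi_0^\vartheta\|_{L^2}^2\le4\pi N+O(b_0^{3/2}),\qquad \arg\tau(0)=\vartheta+O(b_0^2).
$$

The cutoff does not affect $r\le\ell$. For $b_0$ small enough, all these data satisfy the initial hypotheses of Proposition 4.2.

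### 4.5. Shooting

Follow each solution for as long as (E) holds. The parameters cannot degenerate on a compact subinterval of the lifespan. Indeed, $\lambda$ is bounded above and below by smoothness and compact support, $|\tau|\ge\lambda/(2b_*)$, and $\tau$ is bounded by (4.9). So Proposition 4.2 and continuity show that (B) stays strict while (E) holds.

Put $\Gamma_\pm=\pm\operatorname{Im}\tau-\delta\operatorname{Re}\tau$. At a time when (E) holds and $\Gamma_\pm=0$, (4.9) gives

$$
\Gamma_\pm'\ge-2\delta^2+\delta(1-2\delta^2)>0. \tag{4.13}
$$

Let $U_\pm$ be the set of $\vartheta\in[-2\delta,2\delta]$ for which there is a first time $t_1\ge0$ in the lifespan with $\max(\Gamma_+,\Gamma_-)\ge0$, and $\Gamma_\pm(t_1)\ge0$.

The sets $U_+$ and $U_-$ are disjoint, because $\operatorname{Re}\tau(t_1)>0$. They are relatively open, by (4.13) and continuous dependence on the data. They contain $2\delta$ and $-2\delta$ respectively. By connectedness, some $\vartheta$ belongs to neither.

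For this $\vartheta$, conditions (B) and (E) hold throughout the forward lifespan. By (4.9),

$$
0<\operatorname{Re}\tau(t)\le\operatorname{Re}\tau(0)-t/2 .
$$

The lifespan is therefore at most $2\operatorname{Re}\tau(0)$. Since $b_0$ can be taken arbitrarily small, Theorem 1 follows. ∎
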